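\documentclass[11pt, letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ov}{\mathrm{ov}}
\newcommand{\Sync}{\textsc{Sync}}

\title{\textbf{The Optimal Overhead of Interactive Coding\\ with Unbounded Noise}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two parties wish to run an $N$-bit protocol over a channel that obliviously flips $T$ bits, where $T$ is arbitrary and unknown to them. Fargion, Gelles, and Gupta (2024) achieved this with $O(N+T)$ communication and exponentially small failure probability. Dani et al.\ (2018) achieved a rate approaching one, but with polynomially small failure probability and a logarithmic loss in the overhead.

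We determine the optimal overhead up to a constant factor. For every $k$, we give an efficient coding scheme with failure probability $2^{-k}$ and expected length
\[
N+O\big(\sqrt{N(T+1)}+T+k\big).
\]
We prove a matching lower bound for all $T\ge1$ and $k\ge\log N$. It holds for an alternating protocol, even against schemes that share randomness and choose their order of speaking adaptively. The same argument shows that the interactive capacity under random or oblivious noise of rate $\eps$ is $1-\Theta(\sqrt\eps)$, as conjectured by Haeupler (2014).
\end{abstract}

\section{Introduction}
\emph{Interactive coding}, introduced by Schulman~\cite{Sch92,Sch96}, lets two parties hold a conversation over a noisy channel. Most coding schemes are tuned to a noise level that is known in advance. Dani, Hayes, Movahedi, Saia, and Young~\cite{DHMSY18} dropped this assumption. In their setting the channel flips a finite but arbitrary number $T$ of bits, and the parties know nothing about~$T$. The noise is \emph{oblivious}, that is, independent of the parties' randomness; they show that some such restriction is necessary. Their scheme simulates an $N$-bit protocol with $N+O(\sqrt{N(T+1)\log N}+T)$ bits in expectation, and fails with probability $1/(N\log N)$.

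Fargion, Gelles, and Gupta~\cite{FGG24} reduced the failure probability to $2^{-\Omega(N)}$, with communication $O(N+T)$. The two results are incomparable, since the latter loses a constant factor even when there is no noise. Neither was known to have the right overhead. Dani et al.\ could argue near-optimality only under a conjecture of Haeupler~\cite{Hae14}.

Our first result improves on both schemes.

\begin{theorem}[Main]\label{thm:upper}
For every $k\ge1$ and every two-party binary protocol $\pi$ of length $N$, there is an efficient protocol $\Pi$, using only private randomness, such that the following hold for all inputs and every oblivious noise with an arbitrary, unknown number $T$ of flips.
\begin{enumerate}[nosep]
\item The expected length of $\Pi$ is $N+O\big(\sqrt{N(T+1)}+T+k\big)$.
\item With probability at least $1-2^{-k}$, both parties output the transcript of $\pi$ and the length of $\Pi$ is $O(N+T+k)$.
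\end{enumerate}
If $\pi$ is alternating then so is $\Pi$. Otherwise, $\Pi$ has an adaptive order of speaking.
\end{theorem}

Making $\pi$ alternating and setting $k=N$ recovers the main theorem of~\cite{FGG24}. With $k=\eps N$ the failure probability is still exponentially small, and the expected length is $(1+O(\eps))N+O((T+1)/\eps)$. With $k=\sqrt N$ we remove the logarithm from the bound of~\cite{DHMSY18} and lower its failure probability to $2^{-\sqrt N}$.

Our second result is that each term is necessary. For a simulation $\Pi$ of an $N$-bit protocol, let $\ov(T)$ be the supremum of its expected length minus $N$, over all inputs and all noise with at most $T$ flips.

\begin{theorem}\label{thm:lower}
For every sufficiently large even $N$ there is an alternating protocol $\pi_N$ of length $N$ with the following property. Let $k\ge\log N$, and let $\Pi$ simulate $\pi_N$ with failure probability at most $2^{-k}$ under every oblivious noise with finitely many flips. Then
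\[
\ov(T)=\Omega\big(\sqrt{NT}+T+k\big)\quad\text{for all }T\ge1,
\qquad\text{and}\qquad \ov(0)\cdot\ov(1)=\Omega(N).
\]
This holds even if $\Pi$ uses shared randomness, unbounded computation, and an adaptive order of speaking.
\end{theorem}

By the second bound, a scheme that is optimal at $T=1$ must pay $\Omega(\sqrt N)$ at $T=0$, as ours does. Some lower limit on $k$ is needed, since a scheme that gives up with probability $2^{-k}$ saves about $2^{-k}N$ rounds in expectation.

The proof also applies when the noise rate is known. Haeupler~\cite{Hae14} achieved rate $1-O(\sqrt\eps)$ against random and oblivious noise of rate $\eps$, and conjectured that this is optimal, including for alternating protocols. We confirm this.

\begin{corollary}\label{cor:capacity}
As $\eps\to0$, the best rate of interactive coding with vanishing failure probability is $1-\Theta(\sqrt\eps)$, both over the binary symmetric channel with crossover probability $\eps$ and against an $\eps$ fraction of oblivious flips. This holds for alternating protocols and for general protocols, with adaptive simulations allowed.
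\end{corollary}

We do not determine the constants. We also do not construct schemes with $\ov(0)=o(\sqrt N)$, which by Theorem~\ref{thm:lower} must be suboptimal at $T=1$.

\subsection{Techniques}
\paragraph{Separating speed from correctness.}
A fast \emph{core} protocol does the simulation, but never terminates and is allowed to be wrong. At geometrically spaced \emph{checkpoints} the parties compare long fingerprints and decide whether to stop. The parameter $k$ affects only the checkpoints, so its cost is additive. Authenticating messages, doubling, and detecting termination by silence all follow~\cite{DHMSY18,FGG24}.

\paragraph{Adapting to the noise.}
If the core has fallen $w$ rounds behind schedule, it checks its work once every $N/w$ rounds or so. A flip then wastes $O(N/w)$ rounds, which adds $O(N)$ to $w^2$. Shrinking blocks appear in~\cite{DHMSY18}, but there every check costs $\Theta(\log N)$ bits. We use constant-size checks, as in~\cite{Hae14}. The parties must then agree on the block length at almost no cost. They do so in rare handshakes whose times are random, and hence hard for oblivious noise to hit. Hiding control information from oblivious noise was also used in~\cite{HV17}.

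\paragraph{The lower bound.}
Like Kol and Raz~\cite{KR13}, we consider pointer chasing and follow what an observer learns. The input bits off the true path that he learns are \emph{wasted}. Since he learns about one bit per round, a scheme with overhead $R$ wastes $O(R)$ bits. We show that this makes the scheme rigid: in all but $O(R)$ rounds, the transmitted bit is essentially the next bit of the path. Hence, in most windows of $r\ll N/R$ rounds, almost every string is a plausible transcript. A flip in such a window goes unnoticed and sends the parties down different paths, which wastes $\Omega(r)$ bits. So $R\gtrsim T\cdot N/R$. This makes rigorous the heuristic argument in~\cite[Section~3]{Hae14}.

With an adaptive order of speaking, the observer cannot simply be told who transmits, as that would cost a logarithmic factor. We tell him just enough, using a discrete version of the protocol for AND of Braverman, Garg, Pankratov, and Weinstein~\cite{BGPW13}.

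\subsection{Related Work}
See~\cite{Gel17} for a survey of the field, and~\cite{GI19} for unbounded erasures. Kol and Raz~\cite{KR13} proved that the rate over the binary symmetric channel is at most $1-\Omega(\sqrt{\eps\log(1/\eps)})$ for a certain non-alternating protocol and simulations with a fixed order of speaking. Haeupler's scheme~\cite{Hae14} shows that this bound fails for alternating protocols and for adaptive simulations, and no bound matching his was known (see, e.g.,~\cite{AM24}). Efremenko, Kol, Paramonov, and Saxena~\cite{EKPS23} showed, over large alphabets, that fixed-order simulations of general protocols have rate bounded away from one. We use the adaptive model of~\cite{GHS14,Hae14}, which is also studied as half-duplex communication~\cite{HIMS18}.

\subsection{Paper Outline}
Section~\ref{sec:prelim} sets up the model and our tools. Section~\ref{sec:upper} describes and analyzes the coding scheme. Section~\ref{sec:lower}, which is independent of it, proves Theorem~\ref{thm:lower} and Corollary~\ref{cor:capacity}.

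\section{Preliminaries}\label{sec:prelim}
\paragraph{Notations.}
Logarithms are base 2, $H_2$ is the binary entropy function, and $x^+=\max\{x,0\}$. We write $\gamma>0$ for a sufficiently small absolute constant. By padding, we assume that $N$ is even and sufficiently large.

\subsection{Interactive Protocols and the Noise Model}
In a noiseless protocol $\pi$, the transcript so far determines who speaks next, and together with the speaker's input it determines the next bit. The protocol is \emph{alternating} if Alice speaks in the odd rounds and Bob in the even ones. A string is \emph{consistent} with a party's input if that party's bits in it are the ones $\pi$ prescribes. A string consistent with both inputs is a prefix of the true transcript.

In each round of a simulation, each party either transmits a bit or listens. The \emph{noise} is a set of flipped rounds, of size $T$. It may depend on the protocols and the inputs, but not on the parties' randomness. If exactly one party transmits, the other hears that bit, inverted if the round is flipped. If both transmit, nothing is delivered. If both listen, each hears an arbitrary bit that the noise has fixed in advance, free of charge. The last two cases come from~\cite{GHS14,Hae14}; they do not arise between active parties when the order of speaking is fixed. As in~\cite{FGG24}, a party that has terminated is regarded as transmitting zeros.\footnote{The convention for silent rounds in~\cite{DHMSY18} is slightly different.}

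The \emph{length} $L$ is the number of rounds until both parties have terminated. The simulation \emph{fails} unless both output the transcript of $\pi$. It is \emph{efficient} if it runs in time polynomial in $N$ and $L$, given oracle access to $\pi$.

\subsection{Tools}
\begin{lemma}[Authenticated messages]\label{lem:auth}
There is an efficient randomized encoding of $n$-bit messages into $O(n)$ bits, with an efficient decoder that may output $\bot$, such that:
\begin{enumerate}[nosep]
\item fewer than $\gamma n$ flips are always corrected;
\item under any fixed set of flips, the decoder outputs the message or $\bot$, except with probability $2^{1-n}$;
\item a uniformly random string decodes to $\bot$, except with probability $2^{2-n}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The algebraic manipulation detection code of~\cite{CDFPW08} maps $n$ bits to $3n$ bits and satisfies (2). Compose it with a Justesen code~\cite{Jus72} under bounded-distance decoding. This gives (1). It preserves (2), because the Justesen code is linear. A uniform string is an encoding of any given message plus uniform noise, so (3) follows by applying (2) to two different messages.
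\end{proof}

\paragraph{Hashing.}
An \emph{$\eta$-biased} string of length $m$ can be generated efficiently from a seed of $O(\log(m/\eta))$ bits~\cite{NN93}. For such a string, any system of linear equations over $\mathbb F_2$ holds with probability within $\eta$ of its probability for a uniform string. Hence the answers to $j$ adaptive linear queries are within statistical distance $2^j\eta$ of those for a uniform string. A \emph{hash bit} of a string $z$ is the inner product of $z10\cdots0$ with the next unused segment of the biased string. A \emph{fingerprint} consists of $j$ hash bits. The fingerprints of two fixed distinct strings agree with probability at most $2^{-j}+\eta$.

\begin{theorem}[\cite{BKN14,Hae14}]\label{thm:fallback}
Every alternating protocol of length $n$ has an efficient alternating simulation of length $O(n)$, with private randomness, that succeeds with probability $1-2^{-\gamma n}$ whenever at most $\gamma n$ bits are flipped.
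\end{theorem}

The next lemma lets Bob follow a slowly changing integer held by Alice. Codes for this task appear in~\cite{ORS09}, and tree codes of logarithmic depth are used in~\cite{BKN14}.

\begin{lemma}[Tracking]\label{lem:track}
Let $h_0=0,h_1,\dots,h_q$ be integers with $|h_i-h_{i-1}|\le1$. There are deterministic $\mathrm{poly}(q)$-time algorithms by which a sender emits one constant-size symbol after reading each $h_i$, and a receiver outputs an estimate $\hat h_i$ after each symbol. If $e$ symbols are corrupted, then $\hat h_i\ne h_i$ for only $O(e)$ indices.
\end{lemma}
\begin{proof}
Let $g=\lceil\log q\rceil$. A ternary tree code of depth $2g$, distance $1/2$, and constant alphabet can be constructed in time $2^{O(g)}$~\cite{Sch96}. That is, the encoding is online, and two inputs that first differ $j$ positions from their end have encodings differing in at least $j/2$ places.

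Cut the indices into groups of $g$. Let $a_j$ be the value just before group $j$. The symbols of group $j$ carry an error-correcting encoding of $a_j$. The symbols of groups $j$ and $j+1$ carry the tree encoding of the increments from the start of group $j$. During group $j+1$, the receiver decodes $a_j$, decodes the increments by exhaustive minimum-distance search, and adds them up. During the first group he uses $a_1=0$.

A wrong $a_j$ requires $\Omega(g)$ corruptions in group $j$ and spoils $g$ estimates. Wrong increments at index $i$ require an interval ending at $i$ in which a quarter of the symbols are corrupted. Covering such indices greedily from the right by disjoint intervals shows that there are at most $4e$ of them.
\end{proof}

\section{A Coding Scheme with Optimal Overhead}\label{sec:upper}
Extend $\pi$ indefinitely by alternating zeros. Each party keeps a transcript that is consistent with its own input. In a \emph{data round} it appends one bit, transmitting or listening as $\pi$ prescribes. In all other rounds Alice transmits if the round is odd and Bob if it is even, with zeros as filler. All time intervals and all truncation points are even. Thus the scheme is alternating whenever $\pi$ is.

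Let $\lambda_t$ be the length of the longest common prefix of the two transcripts after $t$ rounds. Note that $t-\lambda_t$ never decreases.

\begin{proposition}[The core]\label{prop:core}
For every constant $K$ there is an efficient protocol, with private randomness and no termination rule, such that $\E[(t-\lambda_t)^2]=O_K(N(T+1))$ for every $t\le KN$.
\end{proposition}

\subsection{The Core}
Time is divided into \emph{slots} of $\ell_0=\Theta(\log^2N)$ rounds. A slot has room for an authenticated message of $\Theta(\log^2N)$ bits from Alice, followed by one from Bob. Let $\Lambda=\Theta(N^{0.6})$ be a multiple of $\ell_0$, and let $B=\Theta(N^{0.3})$ be even.

\paragraph{Synchronizing.}
Alice keeps a \emph{base} $p$, initially $0$, up to which the transcripts agree. If her transcript has length $a$, the \emph{tested lengths} are $p$, $a$, and all $a-2^i\ge p$ with $i\ge1$. The procedure \Sync{} takes $\ell_0$ rounds. Alice sends $p$, $a$, a fresh seed for an $N^{-10}$-biased string, and a $\lceil10\log N\rceil$-bit fingerprint of her prefix of each tested length. Bob replies with the largest tested length at which his own prefix matches, and both cut their transcripts to this length.

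Let $P_t$ be the largest tested length at which the transcripts agree at time $t$. The \emph{delay} at time $t$ is
\[
w=\sqrt N+t-P_t .
\]
After a successful \Sync{}, both parties know the delay at its start. The choice of tested lengths gives $a-P_t\le2(a-\lambda_t)$, which has the following consequence.

\begin{observation}\label{obs:loss}
Suppose that a successful \Sync{} starts at delay $w$ and leaves transcripts of length $p'$. If, $\ell$ rounds after it ends, the common prefix has length at least $p'+\ell-D$, then the delay is at most $w+\ell_0+2D$.
\end{observation}
\begin{proof}
We have $a\le p'+\ell$, so $P_t\ge2\lambda_t-a\ge p'+\ell-2D$.
\end{proof}

\paragraph{Frames.}
Alice privately picks independent times $\sigma_1<\sigma_2<\cdots$. The time $\sigma_1$ is a uniformly random slot boundary in $[0,\sqrt N]$. For $f\ge2$, $\sigma_f$ is a uniformly random slot boundary in $[(2f-2)\Lambda,(2f-1)\Lambda)$. \emph{Frame} $f$ lasts from $\sigma_f$ to $\sigma_{f+1}$, so its length is between $\Lambda$ and $3\Lambda$. Its first slot is the \emph{handshake}: a \Sync{} in which Alice also sends $\sigma_{f+1}$.

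Both parties start out \emph{idle}. An idle Alice sends fresh random bits in place of her message in every slot, except in handshakes. An idle Bob decodes Alice's message in every slot. If he gets $\bot$, he replies with fresh random bits. Otherwise he replies as in \Sync{}, runs the frame until the announced time, and becomes idle again. If Alice gets a valid reply in a handshake, she makes the agreed length her base and runs the frame. If not, she stays idle until the next handshake.

A party running a frame never cuts its transcript below the length agreed in the handshake, and ignores invalid messages and requests. The frame is \emph{sparse} if the delay at its start is less than $\Lambda$, and \emph{dense} otherwise.

\paragraph{Sparse frames.}
The handshake also carries a uniformly random even offset in $[0,B)$. It defines \emph{zones}: intervals of $\ell_0+2$ rounds that start at this offset and repeat every $B$ rounds. Zones that do not fit in the frame are ignored. The frame is a sequence of \emph{runs}. Each run begins with a \Sync{} (the first with the handshake), in which Alice also sends a separate fresh seed for an $N^{-3}$-biased string.

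In a run that starts at delay $w$, the parties perform data rounds until the first zone that begins at least $N/w$ rounds later. These rounds form a \emph{block}. In the first two rounds of that zone they exchange one hash bit of their transcripts. If the bits agree, they begin the next block at once. Otherwise they use the rest of the zone for a \Sync{}, which begins a new run.

\paragraph{Dense frames.}
Let $w$ be the delay at the start of the frame and let $q=\lceil w\Lambda/(C_1N)\rceil$, where $C_1$ is a large constant depending on $K$. Note that $q=\Omega(N^{0.2})$. Alice sends a fresh seed for a $2^{-4q}$-biased string, as an authenticated message of $\Theta(q)$ bits. The rest of the frame consists of $q$ \emph{iterations}, each with $O(1)$ control rounds followed by $b$ rounds for data. Here $b$ is the largest even number that fits. Since $w=O(N)$ and $C_1$ is large, we have $b\ge2$ and $b=\Theta(N/w)$, and only $O(q)$ rounds are not available for data.

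Each party views its transcript above the base as a stack of $b$-bit blocks. An iteration proceeds as follows.
\begin{enumerate}[nosep]
\item Alice sends the next symbol of Lemma~\ref{lem:track} for the height of her stack, and three hash bits of her stack.
\item Bob compares his estimate $\hat h$ with his own height $h_B$ and sends an instruction. If $\hat h<h_B$, it is ``Bob pops''. If $\hat h=h_B$ and the hash bits match his own, it is ``both extend''. Otherwise it is ``Alice pops''.
\item Each party follows the instruction as it knows it. To extend is to perform $b$ data rounds and push the resulting block. Popping an empty stack does nothing.
\end{enumerate}

\subsection{Analysis}
An \emph{accident} is a fingerprint collision in a \Sync{}, or a wrong decoding, other than $\bot$, of a handshake message or of the random bits sent in its place. Suppose there has been no accident. Then Bob runs a frame only after a genuine handshake, so he is idle at the start of every frame. Alice runs a frame only if Bob does. Hence whatever an idle party decodes is a genuine message or a uniform string, plus fixed noise. By Lemma~\ref{lem:auth}, the probability of an accident within $O(N)$ rounds is at most $N^{-5}$.

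Let $w_f$ be the delay at time $\sigma_f$, or $0$ if an accident has occurred by then. We have
\begin{equation}\label{eq:trivial}
w_{f+1}\le w_f+3\Lambda .
\end{equation}
Indeed, neither party cuts below $P_{\sigma_f}$ during frame $f$, and this length is still tested at the end of the frame. It is Alice's base if she ran the frame, and otherwise her tested lengths have not changed.

Fix the times $\sigma_f$, and let $T_f$ be the number of flips in frame $f$. Call the frame \emph{jammed} if its handshake has too many flips for Lemma~\ref{lem:auth}(1) to apply. This takes $\Omega(\ell_0)$ flips.

\begin{lemma}\label{lem:frame}
If frame $f$ is not jammed then, conditioned on the execution up to time $\sigma_f$,
\[
\E[w_{f+1}^2]\le\big(1+O(\Lambda/N)\big)w_f^2+O(NT_f).
\]
\end{lemma}
\begin{proof}
An accident sets $w_{f+1}$ to $0$, so we may analyze the frame as if none occurs.

\emph{Sparse frames.} The delay stays in $[\sqrt N,4\Lambda]$. Some flip lands in a zone with probability $O(T_f\ell_0/B)$. This event contributes $O(T_f\ell_0\Lambda^2/B)=O(NT_f)$ to the expectation. So fix an offset for which all zones are free of flips. The parties then agree on all blocks and runs.

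Consider a run that starts at delay $w$ and lasts $\ell$ rounds after its \Sync{}. It has at most $\ell w/N$ checks, and each block has at most $2N/w$ rounds, since $B\ll N/w$. Let $G$ be the number of its blocks from the first flipped one onward, with $G=0$ if there is none. Observation~\ref{obs:loss} applies with $D=2\ell w/N+2GN/w$. As $(N/w)^2\le N$, the square of the delay after the run is at most
\[
\big(1+O(\ell/N)\big)w^2+O(w\ell_0+NG^2).
\]
Every run except the last has $G\ge1$, and then $w\ell_0\le N\le NG^2$. For the last run, $w\ell_0\le w^2\Lambda/N$. Combining the runs,
\[
w_{f+1}^2\le\big(1+O(\Lambda/N)\big)\Big(w_f^2+O(N)\sum_{\text{runs}}G^2\Big).
\]
Imagine continuing a run to the end of the frame, whatever the checks say. This continuation does not depend on the run's hash seed, and it contains a flip if and only if the actual run does. After the first flip, the transcripts differ at every check. Hence $\Pr[G>j]\le2^{-j}+N^{-3}$, and $\E[G^2]=O(1)$. At most $T_f$ runs contain a flip, so $\E\sum G^2=O(T_f)$.

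\emph{Dense frames.} Put $w=w_f$ and $\Delta=(w_{f+1}-w)^+$. By~\eqref{eq:trivial} we have $\Delta\le3w$, so $w_{f+1}^2\le w^2+5w\Delta$. Since $q=O(w\Lambda/N)$ and $b=O(N/w)$, it suffices to prove that $\E[\Delta]=O(q+bT_f)$. If $T_f\ge\gamma q$, this follows from $\Delta\le3\Lambda=O(qb)$. Otherwise Bob receives the seed correctly.

Call an iteration \emph{bad} if it contains a flip, or Bob's estimate is wrong, or the stacks differ but their hash bits agree. Let $F$ be the number of bad iterations. Let $d$ be the total number of blocks in the two stacks above their common part. An iteration that is not bad adds a common block if $d=0$. If $d>0$, it decreases $d$ by one and keeps the common part. A bad iteration increases $d$ by at most two and removes at most one common block. So at most $3F$ iterations are bad or start with $d>0$, and the final common part has at least $q-4F$ blocks. By Observation~\ref{obs:loss}, $\Delta=O(q+bF)$.

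Suppose first that the hash string is uniform. The hash bits of different stacks then agree with probability $1/8$, given the past. With Lemma~\ref{lem:track}, this gives $\E[F]\le O(T_f)+\frac38\E[F]$, so $\E[F]=O(T_f)$. The iterations depend on the hash string only through $3q$ adaptive linear queries, namely the differences of the parties' hash bits. Using the biased string therefore changes $\E[bF]$ by at most $bq2^{-q}=O(1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:core}]
By~\eqref{eq:trivial}, a jammed frame adds $O(\Lambda N)$ to the square of the delay. For the first frame the bound is $O(\Lambda^2)$, since $w_1\le2\sqrt N$. At most $O(T/\ell_0)$ slots have enough flips to jam a handshake. A given slot is the first handshake with probability $O(\ell_0/\sqrt N)$, and a later one with probability $O(\ell_0/\Lambda)$. So the jammed frames add $O(T\Lambda^2/\sqrt N+TN)=O(NT)$ in expectation.

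There are $O(N/\Lambda)$ frames, so the factors $1+O(\Lambda/N)$ in Lemma~\ref{lem:frame} multiply to a constant. Let $f$ be the first frame with $\sigma_f\ge t$. We conclude that $\E[w_f^2]=O(N(T+1))$. Without an accident, $t-\lambda_t\le\sigma_f-\lambda_{\sigma_f}\le w_f$. Accidents contribute at most $N^{-5}t^2$.
\end{proof}

\subsection{Verification and Termination}
Let $W_i=2^iW_0$, where $W_0$ is an even integer equal to a large constant times $\sqrt N+k$. The protocol $\Pi$ consists of \emph{work rounds}, interrupted by \emph{checkpoint} $i$ after $N+W_i$ work rounds, for $i=0,1,\dots$. \emph{Epoch} $i$ is the stretch of work rounds that ends at checkpoint~$i$. It has at least $W_i/2$ rounds.

Let $K_0$ be a large constant. In the epochs with $W_i\le K_0N$, the parties run one continuing execution of the core, with $K=K_0+1$. A party's \emph{candidate} is then the first $N$ bits of its transcript. In each later epoch they run Theorem~\ref{thm:fallback} from scratch on $\pi$, made alternating and padded to length $\Theta(W_i)$, and take the candidates from its outputs. A candidate that is too short, or inconsistent with its holder's input, is discarded.

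Checkpoint $i$ takes $O(W_i)$ rounds.
\begin{enumerate}[nosep]
\item Each party sends $W_i$ fresh random bits.
\item Alice sends an authenticated message of $\Theta(W_i)$ bits. It contains a fresh seed for a $2^{-W_i}$-biased string and a $W_i$-bit fingerprint of her candidate, or says that she has none.
\item Bob answers, in an authenticated message of the same length, whether he received a fingerprint that matches his candidate. At the first match he fixes that candidate as his output.
\end{enumerate}
If Alice hears ``match'', she outputs her candidate and terminates. Either party also terminates if fewer than a quarter of the bits it heard in step~1 are ones.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
\emph{Correctness.} Suppose both parties are active at checkpoint $i$. The bits heard in step~1 are uniform, whatever the noise. So the probability of a termination due to step~1, a wrong decoding, or a fingerprint collision is $2^{-\Omega(W_i)}$. These probabilities sum to at most $2^{-k-1}$. If none of these events occurs, the first to terminate is Alice, after a genuine match. Every match up to then involves equal candidates, which are consistent with both inputs and hence correct. Bob has already fixed his output, so later noise cannot change it.

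\emph{Length.} Let $i_0$ be the first index with $W_{i_0}\ge C_2T+\sqrt{N(T+1)}$, for a large constant $C_2$. From index $i_0$ on, the messages between active parties at checkpoints are decoded correctly, and a party whose partner has left terminates at the next checkpoint. So if both candidates are correct at a checkpoint $i\ge i_0$, both parties have terminated by checkpoint $i+1$. This holds even if they were misled earlier. In that case $L\le N+O(W_i)$.

Let $p_i$ be the probability that a candidate is wrong or missing at checkpoint $i$, when the work rounds are run without termination. In a core epoch, this requires $t-\lambda_t>W_i$ at work round $t=N+W_i$. Proposition~\ref{prop:core} and Markov's inequality give $p_i=O(N(T+1)/W_i^2)$. In a later epoch with $i\ge i_0$, we have $p_i=2^{-\Omega(W_i)}$. Therefore
\[
\E[L]\le N+O\Big(W_{i_0}+\sum_{i\ge i_0}p_iW_i\Big)=N+O(W_{i_0})=N+O\big(\sqrt{N(T+1)}+T+k\big).
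\]
Finally, the first $i\ge i_0$ with $W_i>K_0N$ has $W_i=O(N+T+k)$ and $p_i\le2^{-k-1}$. Together with correctness, this proves item~2. All the components are efficient.
\end{proof}

\section{A Matching Lower Bound}\label{sec:lower}
The protocol $\pi_N$ is pointer chasing on the binary tree whose \emph{nodes} are the strings of length less than $N$. Alice owns the nodes of even length and Bob those of odd length. Each node $v$ has a label $\xi_v\in\{0,1\}$, known to its owner. The \emph{true path} $v_0,\dots,v_{N-1}$ starts at the root and follows the labels. The transcript $Z$ is the list of its labels. A party is \emph{consistent with} $v$ if its labels at the proper ancestors of $v$ all point toward~$v$.

Throughout this section, the labels and the bits heard when both parties listen are independent and uniform. The flips are independent of these and of the protocol's coins. We fix a simulation with failure probability at most $\delta\le1/10$. The main step is the following theorem.

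\begin{theorem}\label{thm:tech}
There are constants $c,\eps_0>0$ such that the following holds. Let $0<\eps\le\eps_0$, and let $T\ge2\eps N$ be an integer or $\infty$. Suppose that each of the first $N$ rounds is flipped independently with probability $\eps$, until $T$ flips have occurred. The later flips may be arbitrary. Then
\[
R:=(\E[L]-N)^++H_2(\delta)N+\log N\ \ge\ cN\sqrt\eps .
\]
\end{theorem}

Call a round $t\le L$ a \emph{mismatch} if both parties transmit or both listen. The next lemma is a form of the information bound for half-duplex protocols~\cite{HIMS18}.

\begin{lemma}\label{lem:mismatch}
The expected number of mismatches is at most $\E[L]-N+2+\delta N$.
\end{lemma}
\begin{proof}
Condition on Bob's input, the coins, and the flips. By Fano's inequality, the bits Bob hears carry at least $N/2-1-\delta N/2$ bits of information about Alice's input. Given his past, what he hears in round $t$ has entropy at most $\Pr[\text{Bob listens}]$. Given also Alice's input and past, its entropy is $\Pr[\text{both listen}]$. So round $t$ contributes at most $\Pr[\text{Bob listens and Alice transmits}]$. Adding the same bound for Alice shows that the expected number of rounds with exactly one transmitter is at least $N-2-\delta N$.
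\end{proof}

In Sections~\ref{sec:observer}--\ref{sec:flip} we assume, for contradiction, that $R<cN\sqrt\eps$. In particular $\E[L]\le2N$. The hidden constants do not depend on $c$ or $\eps$.

\subsection{The Observer}\label{sec:observer}
We re-enact the execution in front of an observer, who initially sees all the coins of the protocol. The parties send him \emph{messages}, using additional private randomness. These do not affect the distribution of the execution. Each message is classified as \emph{quiet} or \emph{loud}. Let $c_0=1/200$. Each round $t\le L$ has four parts.

\begin{enumerate}
\item \emph{Role test.} A party's \emph{role} is to transmit or to listen. It \emph{deviates} if it does not take its more likely role given the observer's view, with ties broken in a fixed way. Let $m$ be the probability of a mismatch given the view. If $m=0$, both roles are known and the test is skipped. Otherwise let $J=\lfloor\log(c_0/m)\rfloor^+$. In each of $J$ stages, Alice and then Bob send a quiet bit: $1$ if the sender deviates, and a fresh fair \emph{test coin} otherwise. The test stops at the first $0$, which reveals its sender's role. If no $0$ is sent, both parties reveal their roles in two loud messages.

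\item \emph{Main bit.} The \emph{speaker} of the round is Alice if she is known to transmit or Bob is known to listen. Otherwise it is Bob. The speaker sends a loud message $S_t$: its transmitted bit if it transmits, and a private uniform bit if it listens.

\item \emph{Noise.} The observer is told whether the round is flipped. If the non-speaker listens, it hears $S_t$, inverted if the round is flipped. If the speaker listens, it hears another private uniform bit.

\item \emph{Announcements.} Each party that was still active announces whether it terminates now. The announcement is quiet if it is ``no'' and ``yes'' had probability at most $c_0$ given the view. Otherwise it is loud.
\end{enumerate}

This reproduces the channel. If exactly one party transmits, it is the speaker. If the speaker listens, then so does the other party, and they hear independent uniform bits.

Each message, and each bit that a party hears, is a function of the view and of that party's own input and randomness. Hence \emph{the two parties are independent given the view}, and a message changes only the posterior of its sender's input. In particular, if the parties transmit with probabilities $\alpha$ and $\alpha'$, then $m=\alpha\alpha'+(1-\alpha)(1-\alpha')$. So each party deviates with probability at most $m$.

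A \emph{step} is a loud message together with the quiet messages since the previous loud one. The \emph{speaker} of a step is the sender of its loud message. The last message of the execution is loud.

\begin{lemma}\label{lem:observer}
\begin{enumerate}[nosep]
\item During a step and before its loud message, the posterior of each party's input moves by at most $0.01$ in statistical distance.
\item The expected number of deviations, and of loud messages other than main bits, is $O(R)$.
\item The messages other than main bits contribute $O(R)$ to the information that the observer gains about the labels.
\end{enumerate}
\end{lemma}
\begin{proof}
After a party has sent $j\le J$ ones in a test, its probability of deviating is at most $2^jm\le c_0$. Its posterior is a mixture of two fixed distributions with this weight, so the quiet bits of a test move it by at most $c_0$. A quiet announcement also moves it by at most $c_0$. A step contains at most one test and one quiet announcement by each party. This proves~(1).

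Stage $j\le J$ is reached with probability at most $(m+2^{1-j})^2\le16\cdot4^{-j}$. A bit sent in this stage is a fresh coin unless its sender deviates, so it carries at most $2^{j-1}m$ bits of information about the labels. These contributions sum to $O(m)$. The roles are revealed loudly with probability at most $(m+2^{-J})^2=O(m)$, as $2^{-J}<2m/c_0$. By Lemma~\ref{lem:mismatch}, the sum of $m$ over all rounds has expectation $O(R)$.

The announcements are determined by the two termination times, which have entropy $O(\log N)$. For each party, the conditional probabilities of ``yes'' have expected sum at most $1$. So it makes at most $1+1/c_0$ loud announcements in expectation. This proves (2) and~(3).
\end{proof}

\subsection{Wasted Nodes}
At any time, let $q(v)$ be the posterior probability that $\xi_v=1$, and put
\[
\beta(v)=|2q(v)-1|,\qquad\kappa(v)=1-H_2(q(v)).
\]
Let $\rho(v)$ be the posterior probability that the party who does \emph{not} own $v$ is consistent with $v$.

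\begin{definition}
A node $v$ is \emph{wasted} if at some time $\beta(v)\ge1/4$ and $\rho(v)\le0.9$. It is \emph{committed} at step $\tau(v)$, the first step at whose end $\beta(v)\ge1/2$. If there is no such step, $\tau(v)=\infty$.
\end{definition}

For $t>L$, let $S_t$ be a fresh uniform bit. Let $D=\sum_t\big(1-H(S_t\mid\text{the view just before }S_t)\big)$.

\begin{lemma}\label{lem:waste}
The following are all $O(R)$: the deficiency $D$, the expected number of wasted nodes, and the expected number of nodes on the true path that are never committed.
\end{lemma}
\begin{proof}
Evaluate $\kappa$ and $\rho$ at the final view. The labels are independent, so $\E\sum_v\kappa(v)$ is at most the information that the view has about them. By the chain rule and Lemma~\ref{lem:observer}(3),
\begin{equation}\label{eq:total}
\E\sum_v\kappa(v)\le\E[L]-D+O(R)\le N-D+O(R).
\end{equation}

Suppose that the simulation fails with probability $\delta'$ given the final view. The two outputs are independent and agree with probability at least $1-\delta'$. So some string $\hat Z$ is Alice's output with probability at least $1-\delta'$. Thus $p=\Pr[Z\ne\hat Z\mid\text{view}]$ is at most $2\delta'$, and $\E[p]\le2\delta$. Each of the $N$ nodes along $\hat Z$ has $\rho(v)\ge1-p$ and $\kappa(v)\ge1-H_2(\min\{p,1/2\})$. By concavity,
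\begin{equation}\label{eq:useful}
\E\sum_v\kappa(v)\rho(v)\ge N\big(1-2\delta-H_2(2\delta)\big)=N-O(R).
\end{equation}
Subtracting~\eqref{eq:useful} from~\eqref{eq:total} gives $D+\E\sum_v\kappa(v)(1-\rho(v))=O(R)$. Both terms are nonnegative.

As the view grows, $\kappa(v)$ is a submartingale and $\rho(v)$ is a martingale. They depend on the posteriors of different parties, so no message changes both. Hence $\kappa(v)(1-\rho(v))$ is a bounded nonnegative submartingale. If $v$ is wasted, it reaches the constant $0.1\,(1-H_2(5/8))$. By Doob's maximal inequality, $\Pr[v\text{ is wasted}]=O(\E[\kappa(v)(1-\rho(v))])$, with the right side evaluated at the final view. Summing over $v$ gives the second claim.

If $p\le1/4$ and $Z=\hat Z$, every node of the true path is committed by the last step. This fails with probability $O(\delta)$, which gives the third claim.
\end{proof}

\subsection{Rigidity}
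We now show that the nodes of the true path are mostly committed in order, one per round.

\begin{lemma}\label{lem:order}
Let $v$ be a node that is not wasted, with $\tau(v)=\ell<\infty$.
\begin{enumerate}[nosep]
\item Every ancestor $u$ of $v$ that belongs to the other party has $\tau(u)<\ell$.
\item If the parent of $v$ is committed at step $\ell-1$, then the speaker of step $\ell$ owns $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Whenever such an ancestor has $\beta(u)<1/2$, we have $\rho(v)<3/4$. Since $v$ is not wasted, we then also have $\beta(v)<1/4$.

If $\tau(u)\ge\ell$, these bounds hold at the start of step $\ell$. At its end $\beta(v)\ge1/2$, and so $\rho(v)>0.9$. Thus both posteriors moved by more than $0.01$, contrary to Lemma~\ref{lem:observer}(1).

For (2), the bounds hold at the start of step $\ell-1$. During that step, one of the posteriors moves by at most $0.01$. So at its end either $\beta(v)<0.27$, or $\rho(v)<0.76$ and hence $\beta(v)<1/4$. In both cases $\beta(v)$ rises by more than $0.2$ in step $\ell$, so the owner of $v$ is the speaker.
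\end{proof}

Call an index $j\ge1$ \emph{good} if $\tau(v_j)<\infty$ and neither $v_{j-1}$ nor $v_j$ is wasted. By Lemma~\ref{lem:waste}, the expected number of indices that are not good is $O(R)$. Applying Lemma~\ref{lem:order}(1) to $v_j$ and to $v_{j-1}$, we get
\begin{equation}\label{eq:order}
\tau(v_i)<\tau(v_j)\qquad\text{for all }i<j,\text{ whenever $j$ is good}.
\end{equation}

\begin{observation}\label{obs:identify}
If $j$ is good, then $v_j$ is determined by the view at the end of step $\tau(v_j)$.
\end{observation}
\begin{proof}
At that time $\rho(v_j)>0.9$. Hence $\beta(v_{j-1})>0.8$, and so $\rho(v_{j-1})>0.9$. The posterior probability that the true path visits $v_j$ is $\rho(v_j)\rho(v_{j-1})>1/2$. The nodes visited with probability more than $1/2$ form a path. By~\eqref{eq:order}, $v_j$ is the first node on this path that is committed at the current step.
\end{proof}

Let $r$ be the least even integer that is at least $\eps^{-1/2}$. A \emph{window} consists of the rounds $t_0+1,\dots,t_0+r$, where $t_0$ is a positive multiple of $r$ and $t_0+r\le N$. Call a round $t$ \emph{regular} if $t\le L$, it has no mismatch and no deviation, and the main bit is its only loud message.

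\begin{definition}
A window is \emph{tight} if the rounds $t_0,\dots,t_0+r$ are regular, and their steps commit nodes $u_0,\dots,u_r$ of the true path with consecutive good indices.
\end{definition}

\begin{lemma}\label{lem:tight}
The expected number of windows that are not tight is $O(R)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:order}, good indices are committed at distinct steps, in increasing order. In expectation there are $N-O(R)$ good indices, and by Lemma~\ref{lem:observer}(2) there are $\E[L]+O(R)\le N+O(R)$ steps. So the expected number of steps that commit no good index is $O(R)$. Also, in every execution the number of good indices is at most $L$ plus the number of loud messages other than main bits. Hence $\E[(N-L)^+]=O(R)$. With Lemmas~\ref{lem:mismatch} and~\ref{lem:observer}(2), the expected number of irregular rounds among the first $N$ is $O(R)$.

If a window is not tight, then among the rounds $t_0,\dots,t_0+r$ there is an irregular round, or a step that commits no good index, or two consecutive steps that commit good indices $j$ and $j'>j+1$. In the last case $j+1$ is not good. Each such round, step, or index is charged by at most two windows.
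\end{proof}

\subsection{The Cost of a Single Flip}\label{sec:flip}
Let $\eta=10^{-5}$. For a window, let $\omega$ be the view at the end of round $t_0$. Call the window \emph{exposed} at $\omega$ if fewer than $T$ flips have occurred and, conditioned on $\omega$ and on there being no flips in the window:
\begin{enumerate}[nosep,label=(\roman*)]
\item the window is tight with probability at least $1-\eta$;
\item its $r$ main bits are within statistical distance $\eta$ of uniform.
\end{enumerate}

\begin{lemma}\label{lem:exposed}
The expected number of exposed windows is at least $N/(4r)$.
\end{lemma}
\begin{proof}
There are at least $N/r-2$ windows. Since $\eps N\le T/2$, each starts with fewer than $T$ flips with probability at least $1/2$. Given $\omega$, a window has no flips with probability at least $(1-\eps)^r\ge1/2$. So, by Lemma~\ref{lem:tight} and Markov's inequality, (i) fails for $O(R)$ windows in expectation.

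Given the view, future flips are independent of the next main bit. Therefore the quantities $r-H(\text{main bits of the window}\mid\omega,\text{flips in the window})$ sum to at most $D=O(R)$. By Pinsker's and Markov's inequalities, (ii) also fails for $O(R)$ windows in expectation. Finally, $1\le R\le2cN/r$, and $c$ is small.
\end{proof}

\begin{lemma}\label{lem:flip}
Fix a window that is exposed at $\omega$, and let $1\le i\le r/2$. Condition on $\omega$ and on round $t_0+i$ being the only flip in the window. Then, with probability at least $1/2$, at least $r/4-1$ wasted nodes are committed during the window.
\end{lemma}
\begin{proof}
We first study the window without flips. By averaging, fix the test coins of its rounds so that (i) still holds. Call $s\in\{0,1\}^r$ \emph{admissible} if, with these coins, the window is tight with main bits $s$ with positive probability. In a tight window nobody deviates and all announcements are ``no''. So $s$ determines the observer's view throughout the window. By Observation~\ref{obs:identify} it determines the nodes $u_1(s),\dots,u_r(s)$, while $u_0$ is determined by $\omega$. None of $u_1(s),\dots,u_r(s)$ is committed in $\omega$. By Lemma~\ref{lem:order}(2), the transmitter in round $t_0+j$ is the owner of $u_j(s)$. So the roles alternate, in a pattern determined by $\omega$.

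\medskip\noindent\emph{The paths split.}
Write $s'=s\oplus e_i$, and suppose that $s$ and $s'$ are both admissible. We claim that
\begin{equation}\label{eq:split}
u_i(s)=u_i(s')\qquad\text{and}\qquad u_{i+1}(s)\ne u_{i+1}(s').
\end{equation}
Number the steps by their position in the window. The two views coincide until the $i$-th main bit, so $u_{i-1}$ is the same in both. That bit does not affect the posterior of the owner of $u_{i-1}$. At the end of step $i$, this posterior gives probability more than $0.9$ to the label of $u_{i-1}$ pointing to $u_i(s)$, and likewise to $u_i(s')$. So these are the same node $v$.

The owner of $v$ is not the speaker of step $i+1$, and $\rho(u_{i+1}(s))>0.9$ at the end of that step. So at the end of step $i$, under $s$, the label $\xi_v$ points to $u_{i+1}(s)$ with probability more than $0.89$. The same holds for $s'$. If $u_{i+1}(s)=u_{i+1}(s')$, then averaging over the $i$-th main bit shows that this probability exceeded $0.89$ just before that bit. It then exceeded $0.88$ at the end of step $i-1$, so $v$ was already committed. This contradiction proves~\eqref{eq:split}.

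\medskip\noindent\emph{The flip goes unnoticed.}
We use a cut-and-paste argument in the spirit of~\cite{BJKS04}. For admissible $s$, let $\mathcal A(s)$ be the event that Alice is consistent with $u_r(s)$ and that, if fed Bob's bits of $s$, she follows the alternating pattern and transmits her bits of $s$. Define $\mathcal B(s)$ in the same way for Bob. For other $s$, let both events be empty. These events depend only on the respective party's input and state after round $t_0$. Given $\omega$, Alice's events are independent of Bob's, and both are independent of the window's flips and test coins. Put
\[
f(s)=2^{r/2}\Pr[\mathcal A(s)\mid\omega],\qquad g(s)=2^{r/2}\Pr[\mathcal B(s)\mid\omega],
\]
and write $\E_s$ for the average over uniform $s$. For each choice of Bob's bits, the events $\mathcal A(s)$ are disjoint. So $\E_s[f]\le1$, and similarly $\E_s[g]\le1$.

The numbers $2^{-r}f(s)g(s)$ sum to at least $1-\eta$, by (i). Each is at most the probability that the main bits equal $s$ when there are no flips. By (ii), $\E_s[\min\{fg,1\}]\ge1-2\eta$, and therefore $\E_s[\min\{\sqrt{fg},1\}]\ge1-2\eta$. It follows that $\E_s[(\sqrt f-\sqrt g)^2]\le4\eta$. By Cauchy--Schwarz, $\E_s|f-\sqrt{fg}|\le2\sqrt\eta$. Hence $\E_s[\min\{f,1\}]\ge1-4\sqrt\eta$, and the same holds for $g$. Since $xy\ge x+y-1$ on $[0,1]^2$,
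\[
\E_s[f(s)\,g(s\oplus e_i)]\ge1-8\sqrt\eta .
\]

Now let round $t_0+i$ be flipped, and let the test coins be random again. On the event $\mathcal A(s)\cap\mathcal B(s')$, the roles alternate, Alice sees $s$, and Bob sees $s'$. These events are disjoint for different $s$, and we have shown that their union $\mathcal E$ has probability at least $1-8\sqrt\eta$. On $\mathcal E$, the main bits determine $s$.

By Markov's inequality, with probability at least $1/2$ the view just after the last main bit of the window gives $\mathcal E$ probability at least $0.9$. Given such a view, with probability at least $0.9$ Alice is consistent with $u_r(s)$ and Bob with $u_r(s')$. Suppose Alice owns the node $v$ at which these paths split; the other case is symmetric. Then each of Bob's nodes among $u_{i+1}(s'),\dots,u_{r-1}(s')$ has $\beta\ge0.8$ and $\rho\le0.1$. There are at least $r/4-1$ such nodes. They are wasted and committed, and they were not committed in $\omega$.
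\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
In an exposed window, each of the $r/2$ patterns of Lemma~\ref{lem:flip} has probability at least $\eps(1-\eps)^{r-1}\ge\eps/2$. A node is committed only once. By Lemmas~\ref{lem:exposed} and~\ref{lem:flip}, the expected number of wasted nodes is at least
\[
\frac N{4r}\cdot\frac r2\cdot\frac\eps2\cdot\frac12\cdot\Big(\frac r4-1\Big)=\Omega(N\sqrt\eps).
\]
By Lemma~\ref{lem:waste} it is $O(R)=O(cN\sqrt\eps)$. This is a contradiction if $c$ is small enough.
\end{proof}

\subsection{Completing Theorem~\ref{thm:lower}}
\begin{proof}[Proof of Theorem~\ref{thm:lower}]
The guarantees of $\Pi$ also hold on average over random inputs and random noise. Here $\delta=2^{-k}\le1/N$, so $H_2(\delta)N=O(\log N)$.

\emph{The term $k$.} Fix Bob's input and the coins. Let $\mathcal V$ be the set of strings $z$ such that Bob terminates after hearing exactly $z$. Suppose that each of the first $n$ rounds is flipped with probability $1/2$. In these rounds Bob hears uniform bits, independent of Alice's input, and any output he gives is wrong with probability at least $1/2$. Letting $n\to\infty$, we get $\E\sum_{z\in\mathcal V}2^{-|z|}\le2\delta$, where the expectation is over his input and the coins.

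Now let there be no flips, and let $V$ be the string that Bob hears. For each $z$, the probability that $V=z$ and Bob is correct is at most $2^{-N/2}$, because $z$ determines his output. Hence $\E[2^{-|V|}\mid\text{Bob is correct}]\le4\delta\,2^{-N/2}$. By Jensen's inequality,
\[
\E|V|\ge(1-\delta)(N/2+k-2)\ge N/2+k-O(1).
\]
The same holds for Alice. The total number of bits heard is at most $L$ plus the number of mismatches. By Lemma~\ref{lem:mismatch}, $N+2k-O(1)\le2\E[L]-N+3$. So $\ov(T)\ge\ov(0)\ge k-O(1)$.

\emph{The terms $\sqrt{NT}$ and $T$.} For $1\le T\le\eps_0N$, apply Theorem~\ref{thm:tech} with $\eps=T/(2N)$ and no flips after round $N$. This gives $\ov(T)\ge c\sqrt{NT/2}-O(\log N)=\Omega(\sqrt{NT}+T)$. Monotonicity extends the bound to $T\le4N$. For $T>4N$, flip each of the first $T$ rounds with probability $1/2$. Bob terminates correctly within these rounds with probability at most $2^{-N/2}$. So $\E[L]\ge T/2$ and $\ov(T)\ge T/4$.

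\emph{The trade-off.} For $0<p\le1/2$, apply Theorem~\ref{thm:tech} with $T=1$, $\eps=p/N$, and no flips after round $N$. A flip occurs with probability at most $p$, and $\log N=O(\ov(0))$. So, for an absolute constant $C$,
\[
C\cdot\ov(0)+p\cdot\ov(1)\ge c\sqrt{pN}.
\]
Let $p=4C^2\ov(0)^2/(c^2N)$. If $p\le1/2$, we get $p\cdot\ov(1)\ge C\cdot\ov(0)$, that is, $\ov(0)\cdot\ov(1)\ge c^2N/(4C)$. Otherwise $\ov(1)\ge\ov(0)=\Omega(\sqrt N)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:capacity}]
Rate $1-O(\sqrt\eps)$ is achieved in~\cite{Hae14}. For the converse, fix $\eps\le\eps_0$, and let $N\to\infty$ and $\delta\to0$. For the binary symmetric channel, Theorem~\ref{thm:tech} with $T=\infty$ gives $\E[L]\ge(1+c\sqrt\eps-o(1))N$. A scheme that withstands an $\eps$ fraction of oblivious flips has length at least $N/2$, by Lemma~\ref{lem:mismatch}. So it withstands $T=\lfloor\eps N/2\rfloor$ flips. Theorem~\ref{thm:tech}, with flip probability $T/(2N)$ and no flips after round $N$, shows that its length is at least $(1+\Omega(\sqrt\eps))N$.
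\end{proof}

\end{document}
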